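\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\kl}{\operatorname{kl}}
\newcommand{\K}{\mathcal{K}}

\title{Counting rigid graphs with a prescribed number of edges}
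\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotic formula, with relative error $o(1)$, for the number of labelled graphs with $n$ vertices and $m$ edges that are generically rigid in $\R^d$. It holds for every fixed $d\ge2$ and all $m=O(n)$, down to the smallest possible value $m=dn-\binom{d+1}{2}$. Rigidity on the line is connectedness, so this is the higher-dimensional counterpart of the formulas of Cayley and of Bender, Canfield and McKay. For instance, the number of Laman graphs is asymptotic to $c\,n^{2n-7/2}\gamma^n$, with explicit constants $c\approx0.0552$ and $\gamma\approx0.39756$. The main step is to show that a random graph of minimum degree at least $d+1$ is rigid with high probability as soon as it has $dn-\binom{d+1}{2}$ edges. No combinatorial characterization of rigidity is used. The same formula counts the graphs that contain $d$ edge-disjoint spanning trees.
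\end{abstract}

\section{Introduction}

Cayley's formula $n^{n-2}$ counts the connected graphs on $n$ labelled vertices that have as few edges as possible. Bender, Canfield and McKay~\cite{BCM} found an asymptotic equivalent for the number of connected graphs with $n$ vertices and any number $m$ of edges, and their formula has since been derived in several ways. Pittel and Wormald~\cite{PW05} split a connected graph into its $2$-core and the trees attached to it. Van der Hofstad and Spencer~\cite{HS} followed an exploration process; see also~\cite{CS}. Coja-Oghlan, Moore and Sanwalani~\cite{CMS} realized the graph as the giant component of a larger random graph. Andreis and Veshaj~\cite{AV} recently carried this last idea over to graphs with several vertex types and prescribed edge counts, and obtained the exponential rate from the large deviation results of~\cite{AKLP}. Their paper is our starting point.

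Connectedness is the first of a sequence of properties. Place the vertices of a graph at generic points of $\R^d$ and regard the edges as bars of fixed length. The graph is \emph{rigid} if this framework can only move as a whole~\cite{AR}. For $d=1$ the rigid graphs are the connected graphs, and the minimal ones are the trees. In general a rigid graph needs at least $dn-\ell$ edges, where
\[
\ell=\binom{d+1}{2};
\]
this is Maxwell's count. For $d=2$, applying the count to all subgraphs characterizes the minimally rigid graphs~\cite{PG,Lam}, which are known as Laman graphs. For $d\ge3$ this characterization is false. We are not aware of an earlier asymptotic formula for the number of rigid graphs in any dimension $d\ge2$.

More is known about rigidity of random graphs. In the plane, a giant rigid component appears in $G(N,c/N)$ at the threshold for $2$-orientability~\cite{KMT,BLM}. The threshold for $d$-orientability is the point $c_d$ at which the $(d+1)$-core reaches average degree $2d$~\cite{CSW,FR}. Lew, Nevo, Peled and Raz~\cite{LNPR} found the threshold for the whole graph to be rigid, and conjectured that the planar picture of the giant rigid component persists in every dimension. Krivelevich, Lew and Michaeli~\cite{KLM} obtained a giant rigid component for large $c$. The closest earlier work is that of Peled~\cite{Pel}. He determined the rigidity rank of sparse random graphs up to $o(N)$, and showed that $G(N,c/N)$ is independent below $c_d$ while its rigidity closure has a giant clique above $c_d$. We do not use these results. An asymptotic count needs exact rigidity, and it needs it for graphs that have no edge to spare.

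Here we prove the analogue of the Bender--Canfield--McKay formula in every dimension, throughout the sparse regime. As in~\cite{PW05} we decompose the graph around its core, and as in~\cite{CMS,AV} we compare it with a larger random graph. The main new ingredient is that, for all but a superexponentially small fraction of sparse graphs, the rigidity rank is given up to $o(n)$ by counting edges in vertex sets. A switching argument then removes the error $o(n)$ altogether.

\subsection{Minimally rigid graphs}

We begin with the case that corresponds to Cayley's formula. For $x>0$ put
\begin{equation}\label{eq:notation}
f_k(x)=\sum_{i\ge k}\frac{x^i}{i!},\qquad P_k(x)=\e^{-x}f_k(x),\qquad y(x)=\frac{x^d}{d!\,f_d(x)} .
\end{equation}
Let $\lambda_*$ be the unique positive solution of $x=2d(1-y(x))$; see Lemma~\ref{lem:calib}.

\begin{corollary}\label{cor:min}
Fix $d\ge2$, and set $y_*=y(\lambda_*)$ and $\eta_*=\lambda_*+dy_*$. The number of graphs on $[n]$ that are minimally rigid in $\R^d$ is
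\[
(1+o(1))\,\frac{\exp\bigl(-\binom d2y_*-\frac{\eta_*}{2}-\frac{\eta_*^2}{4}\bigr)}{\sqrt{\pi\lambda_*n}}
\Bigl(\frac{n}{\lambda_*}\Bigr)^{dn-\ell}\bigl(f_d(\lambda_*)\,\e^{-\lambda_*/2}\bigr)^n .
\]
\end{corollary}

\begin{remark}[The planar case]
For $d=2$ one has $\lambda_*\approx2.688$ and $y_*\approx0.328$. The number of labelled Laman graphs is therefore asymptotic to $c\,n^{2n-7/2}\gamma^n$, where
\[
\gamma=\lambda_*^{-2}(\e^{\lambda_*}-1-\lambda_*)\,\e^{-\lambda_*/2}\approx0.39756,\qquad c\approx0.0552 .
\]
\end{remark}

\subsection{Rigid graphs with a prescribed number of edges}

All graphs are labelled and simple unless stated otherwise.

\begin{definition}[Rank, closure, rigidity]
Choose points $p_v\in\R^d$, $v\in V$, with algebraically independent coordinates. To each pair $uv$ associate the linear form $z\mapsto\langle p_u-p_v,z_u-z_v\rangle$ on $(\R^d)^V$. The \emph{rank} $r(G)$ of a graph $G$ on $V$ is the dimension of the span of the forms of its edges. The \emph{closure} $\cl(G)$ is the graph of all pairs whose form lies in this span. We call $G$ \emph{rigid} if $\cl(G)$ is complete, and \emph{independent} if $r(G)$ is its number of edges.
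\end{definition}

Let $R_d(n,m)$ be the number of rigid graphs on $[n]$ with $m$ edges, and put
\[
\alpha(x)=\frac x2+d\,y(x).
\]

\begin{theorem}\label{thm:main}
Fix $d\ge2$ and $C>d$. Let $\lambda$ be the largest solution of $\alpha(\lambda)=m/n$, and set
\[
y=y(\lambda),\qquad \eta=\lambda+dy,\qquad \sigma^2=\lambda\alpha'(\lambda)=\frac\lambda2+dy\,(d-dy-\lambda).
\]
As $n\to\infty$, uniformly for $dn-\ell\le m\le Cn$,
\begin{equation}\label{eq:main}
R_d(n,m)=(1+o(1))\sqrt{\frac{1-dy}{2\pi n\sigma^2}}\;
\exp\Bigl(-\binom d2y-\frac\eta2-\frac{\eta^2}{4}\Bigr)
\Bigl(\frac n\lambda\Bigr)^m\bigl(f_d(\lambda)\,\e^{-\lambda/2}\bigr)^n .
\end{equation}
\end{theorem}

To compare with the connected case, divide by the number of all graphs on $[n]$ with $m=an$ edges. The probability that a uniform graph is rigid is then $\exp\{n\varphi_d(a)+O(1)\}$, where
\[
\varphi_d(a)=\log f_d(\lambda)-\frac\lambda2+a\log\frac{2a}{\e\lambda}.
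\]
If we put $d=1$ and $Y=\tanh(\lambda/2)$, the equation $\alpha(\lambda)=a$ becomes $2aY=\log\frac{1+Y}{1-Y}$ and the rate becomes $\log\frac{2Y}{\sqrt{1-Y^2}}-a\log(\e Y)$. This is the rate of~\cite{BCM}, and the one-type case of the rate in~\cite{AV}.

The probabilistic content of Theorem~\ref{thm:main} is the following statement. We write whp for ``with probability tending to one''.

\begin{theorem}\label{thm:core}
Fix $d\ge2$, and let $s\to\infty$ and $\mu/s\to b\in[d,\infty)$. Let $H$ be uniform among the graphs on $[s]$ with $\mu$ edges and minimum degree at least $d+1$. Then whp
\[
r(H)=\min\{\mu,\;ds-\ell\}.
\]
In particular, if $\mu\ge ds-\ell$, then $H$ is whp rigid in $\R^d$.
\end{theorem}

Given its order and size, the $(d+1)$-core of $G(N,c/N)$ is uniform. For $c>c_d=\lambda_*/P_d(\lambda_*)$ its average degree tends to a limit larger than $2d$; see~\eqref{eq:psw}. So for every $c>c_d$ the core itself is whp rigid, and so is every graph obtained from it by successively adding vertices with $d$ neighbours. This gives the giant rigid component predicted in~\cite{LNPR}.

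\begin{remark}[Edge-disjoint spanning trees]\label{rem:trees}
Another extension of connectedness is to ask for $d$ edge-disjoint spanning trees. Corollary~\ref{cor:min} and Theorems~\ref{thm:main} and~\ref{thm:core} hold for this property too, with $\ell$ replaced by $d$. The proof is the same, as explained in the appendix. For tree packing in $G(n,p)$, see~\cite{GPS}.
\end{remark}

\begin{remark}[Several types, and the limits of the result]\label{rem:types}
The multitype ensembles of~\cite{AV} contain a fraction $\e^{-O(n)}$ of all graphs with the same order and size. Proposition~\ref{prop:rank} below therefore applies to them, even after conditioning on any event of probability $\e^{-O(n)}$. It shows that whp
\[
r(G)=m-\max_{S\subseteq V}\bigl(e(S)-d|S|\bigr)+o(n),
\]
where $e(S)$ is the number of edges inside $S$. We do not derive an explicit count for several types, and we do not treat $m/n\to\infty$.
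\end{remark}

\section{Proof of Theorem~\ref{thm:main}}

Sections~\ref{sec:prelim}--\ref{sec:count} reduce the enumeration to a question about cores. Sections~\ref{sec:rank}--\ref{sec:core} prove Theorem~\ref{thm:core}, and the last subsection evaluates the resulting sum. Throughout, $d\ge2$ is fixed. We write $\Ent(\tau)=-\tau\log\tau-(1-\tau)\log(1-\tau)$, and $\kl(\cdot\,|\,\cdot)$ for the relative entropy of two Bernoulli laws.

\subsection{Rigidity, cores and peeling}\label{sec:prelim}

The rank $r$ is the rank function of a matroid on the set of pairs. We use only the following standard facts about it. See~\cite{GSS,TW} for the first three and~\cite{BR,Whi} for the last.
\begin{enumerate}[(R1)]
\item The complete graph on $k\ge2d$ vertices has rank $dk-\ell$. Rank is additive over vertex-disjoint unions.
\item If $v$ has degree at most $d$, then $r(G)=r(G-v)+\deg v$.
\item Let $G$ be rigid, with at least $2d$ vertices. Delete an edge $uw$ and add a new vertex adjacent to $u$, $w$ and $d-1$ further vertices. The result is rigid.
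\item The complete bipartite graph $K_{d+1,k}$ is rigid for $k\ge d^2$.
\end{enumerate}
A \emph{circuit} is a minimal dependent set of edges. By (R2), it has minimum degree at least $d+1$ on the vertices that it meets.

The \emph{excess} of a vertex set $S$ is $\ex(S)=e(S)-d|S|$. We call $S$ \emph{saturated} if no vertex outside $S$ has $d$ or more neighbours in $S$. The \emph{saturation} of a set is obtained by adding such vertices for as long as possible, which does not decrease the excess.

A \emph{body} of $G$ is a maximal clique of $\cl(G)$ with at least $2d$ vertices. By (R1) and (R2), a body is saturated in $\cl(G)$, and hence in $G$. In particular, two bodies share at most $d-1$ vertices.

The \emph{core} of $G$ is its largest subgraph of minimum degree at least $d+1$, possibly empty. It is reached by repeatedly deleting vertices of degree at most $d$. Suppose $G$ has $n$ vertices and $m$ edges, and its core has $s=n-t$ vertices and $\mu$ edges. The \emph{deficiency} of $G$ is
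\[
\df(G)=dt-(m-\mu)=\ex(\text{core})-\ex(V)\ge0 .
\]
By (R2), $r(G)=r(\text{core})+dt-\df(G)$. Since $r(\text{core})\le ds$, we obtain for $n\ge2d$:
\begin{equation}\label{eq:peel}
\begin{aligned}
&\text{if $G$ is rigid, then $\df(G)\le\ell$;}\\
&\text{if $s\ge2d$, then $G$ is rigid if and only if $\df(G)=0$ and its core is rigid.}
\end{aligned}
\end{equation}

\subsection{Calibration of the parameter}

Let $D$ be a Poisson variable with parameter $x$, conditioned to be at least $d+1$. Since $f_{d+1}=(1-y)f_d$ and $xf_d'=(x+dy)f_d$, we have
\begin{equation}\label{eq:moments}
\theta(x):=\E D=\frac{x}{1-y(x)},\qquad
\frac{\E D(D-1)}{\E D}=x+dy(x),\qquad
\frac{(d+1)\Prob(D=d+1)}{\E D}=y(x).
\end{equation}
The function $y$ decreases from $1$ to $0$. The mean $\theta$ increases from $d+1$ to $\infty$, with $\theta'=\operatorname{Var}(D)/x>0$. As $d+1<2d$, there is a unique $\lambda_*>0$ with $\theta(\lambda_*)=2d$. For real $a$, define
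\[
g_a(x)=\log f_d(x)-\frac x2-a\log x .
\]

\begin{lemma}\label{lem:calib}
\begin{enumerate}[(a)]
\item We have $\alpha<d$ on $(0,\lambda_*)$, $\alpha(\lambda_*)=d$, and $\alpha'>0$ on $[\lambda_*,\infty)$. So for $a\ge d$ there is a unique $\lambda(a)\ge\lambda_*$ with $\alpha(\lambda(a))=a$. It is the unique minimizer of $g_a$ on $(0,\infty)$.
\item On $[\lambda_*,\infty)$ we have $dy(x)<1$, and $x/P_d(x)$ has positive derivative.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $\alpha-d=(1-y)(\theta/2-d)$ and $xg_a'(x)=\alpha(x)-a$. For (b), note that $xy'=y(d-dy-x)$. At $\lambda_*=2d(1-y_*)$ this gives $y'=-y_*/2$, so
\begin{equation}\label{eq:alphaprime}
\alpha'(\lambda_*)=\frac{1-dy_*}{2}.
\end{equation}
By (a) this is positive, and $y$ is decreasing. Finally, $x\frac{d}{dx}\log(x/P_d(x))=1-dy(x)$.
\end{proof}

\subsection{Counting graphs by their core}\label{sec:count}

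Let $M(s,\mu)$ be the number of graphs on $[s]$ with $\mu$ edges and minimum degree at least $d+1$. We recall its asymptotics from~\cite{PW03}.

Choose a uniform sequence in $[s]^{2\mu}$ in which every symbol appears at least $d+1$ times, and read it as a list of $\mu$ edges. The resulting multigraph $H^*$ is a configuration model. Its degrees are independent copies $D_1,\dots,D_s$ of $D$, conditioned on their sum being $2\mu$; the parameter $x$ is arbitrary. Given that it is simple, $H^*$ is uniform. Hence
\begin{equation}\label{eq:M}
M(s,\mu)=\frac{(2\mu)!}{2^\mu\mu!}\,\frac{f_{d+1}(x)^s}{x^{2\mu}}\;\Prob(D_1+\dots+D_s=2\mu)\;\Prob(H^*\text{ is simple}).
\end{equation}
The first factor is at most $\sqrt2\,(2\mu/\e)^\mu$, and is asymptotic to this as $\mu\to\infty$.

Suppose that $2\mu/s\to\theta(\lambda)$, and choose $x$ with $\theta(x)=2\mu/s$. By the local limit theorem the conditioning has probability of order $s^{-1/2}$. By Chebyshev's inequality, the empirical degree law and its second moment therefore converge in probability to those of $D$ with parameter $\lambda$. Consequently
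\begin{equation}\label{eq:simple}
\Prob(H^*\text{ is simple})\to\e^{-\eta/2-\eta^2/4},\qquad \eta=\lambda+dy(\lambda).
\end{equation}

We turn to the edges outside the core. Fix $T\subseteq[n]$ with $|T|=t$. An \emph{attachment} is a set of edges, each meeting $T$, such that the vertices of $T$ can be deleted one at a time, each having degree at most $d$ when it is deleted. It is \emph{full} if it has $dt$ edges. Let $A(n,t)$ be the number of full attachments. These are close to the acyclic automata counted in~\cite{Lis}; we estimate their number with a version of Pr\"ufer's code. Put
\[
h(u)=u(1-u)^{d-1},\qquad I(\tau)=\int_{1/d}^{\max\{\tau,1/d\}}\log\frac{h(1/d)}{h(u)}\,du .
\]
The function $h$ increases on $[0,1/d]$ and decreases on $[1/d,1]$, and $I$ is continuous on $[0,1]$.

\begin{lemma}\label{lem:attach}
Write $A(n,t)=\binom nd^t q(n,t)$. Then $q(n,t)\le1$, and the following hold.
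\begin{enumerate}[(a)]
\item If $t/n\to\tau\in(0,1/d)$, then $q(n,t)\to1-d\tau$.
\item Uniformly in $t\le n$, we have $q(n,t)\le\exp\{-nI(t/n)+o(n)\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a full attachment, always delete the smallest vertex of $T$ of degree at most $d$. Call the deleted vertices $v_t,v_{t-1},\dots,v_1$, in this order, and let $N_k$ be the neighbourhood of $v_k$ when it is deleted. Each $N_k$ has $d$ elements, and
\begin{equation}\label{eq:code}
X_k:=|T\cap(N_1\cup\dots\cup N_k)|\le k-1\qquad(1\le k\le t).
\end{equation}
When $v_1,\dots,v_k$ remain, the degree of $v_i$ is $d$ plus the number of sets among $N_1,\dots,N_k$ that contain it. So $v_k$ is the smallest remaining vertex of $T$ outside $N_1\cup\dots\cup N_k$, and the sequence $(N_k)$ determines the attachment.

Conversely, this rule decodes every sequence of $d$-sets satisfying~\eqref{eq:code} into a full attachment with that code. Hence $q(n,t)$ is the probability of~\eqref{eq:code} for independent uniform $d$-subsets $N_k$ of $[n]$.

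(a) Put $\xi_k=X_k-X_{k-1}$, with $X_0=0$. Any fixed number of the $\xi_k$ converge jointly to independent $\mathrm{Bin}(d,\tau)$ variables. Moreover $\xi_k\le|N_k\cap T|$, and the latter variables are independent and bounded, with mean $d\tau+o(1)<1$. So the probability that~\eqref{eq:code} fails at some $k>k_0$ is exponentially small in $k_0$, uniformly in large $n$. The limit of $q(n,t)$ is thus the probability that a walk with $\mathrm{Bin}(d,\tau)$ steps is less than $k$ at every time $k\ge1$. By the ballot theorem~\cite{Tak} this is $1-d\tau$.

(b) Consider only those $k\ge1$ for which $u_k=(t-k)/n$ exceeds $1/d$, and define $\zeta_k$ by $\e^{\zeta_k}=(d-1)u_k/(1-u_k)$. The $\zeta_k$ are positive and decreasing. Summation by parts shows that~\eqref{eq:code} implies $\sum_k\zeta_k(\xi_k-1)\le0$.

If~\eqref{eq:code} holds up to time $k-1$, then at least $t-k$ vertices of $T$ have not yet appeared. Hoeffding's comparison of sampling with and without replacement~\cite{Hoe} then gives
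\[
\E\bigl[\e^{-\zeta_k(\xi_k-1)}\,\big|\,N_1,\dots,N_{k-1}\bigr]\le\e^{\zeta_k}\bigl(1-u_k+u_k\e^{-\zeta_k}\bigr)^d=\frac{h(u_k)}{h(1/d)} .
\]
Hence $q(n,t)\le\prod_kh(u_k)/h(1/d)=\exp\{-nI(t/n)+O(\log n)\}$.
\end{proof}

For $a\ge d$ and $\tau\in[0,1]$ define, with $\lambda=\lambda(a)$,
\begin{equation}\label{eq:U}
U(a,\tau)=\Ent(\tau)+(a-d\tau)\log\frac{2(a-d\tau)}{\e\lambda^2}+(1-\tau)\log f_{d+1}(\lambda)-\tau\log d!-I(\tau).
\end{equation}
This function is continuous.

\begin{proposition}\label{prop:upper}
\begin{enumerate}[(a)]
\item For all $C>d$ and $\eps'>0$ there is $\eps>0$ with the following property. Let $n$ be large, $a\in[d,C]$, $|m-an|\le\eps n$ and $j\le\eps n$. The number of graphs on $[n]$ with $m$ edges, deficiency $j$, and $t$ vertices outside the core is at most
\[
n^m\exp\{n\,U(a,t/n)+\eps'n\}.
\]
\item We have $U(a,\tau)\le g_a(\lambda(a))$, with equality only for $\tau=y(\lambda(a))$.
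\end{enumerate}
\end{proposition}

\begin{proof}
(a) Such a graph consists of a core with $\mu=m-dt+j$ edges and an attachment with $dt-j$ edges. Add $n'=\lceil\sqrt\eps\,n\rceil$ new vertices. Fix a deletion order for the attachment, and join a vertex deleted with degree $d-i$ to $i$ of the new vertices. There are at least $(n'/d)^j$ ways to do this. Each produces a full attachment, from which the original can be recovered. So the number of graphs is at most
\[
\binom nt\,M(n-t,\mu)\,(d/n')^j\,A(n+n',t).
\]
Bound $M$ by~\eqref{eq:M} with $x=\lambda(a)$, dropping both probabilities, and bound $A$ by Lemma~\ref{lem:attach}(b). The powers of $n$ combine to $n^{\mu+dt-j}=n^m$. The remaining factors give $\exp\{nU(a,t/n)\}$, up to an error in the exponent that is at most $\eps'n$ for small $\eps$, by uniform continuity.

(b) Write $\lambda=\lambda(a)$ and $y=y(\lambda)$. Using $\lambda/2=a-dy$ and $d!\,f_{d+1}(\lambda)=\lambda^d(1-y)/y$, we find $U(a,y)=g_a(\lambda)$ and
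\[
\partial_\tau U=\log\frac{(1-\tau)y}{\tau(1-y)}-d\log\frac{a-d\tau}{a-dy}-I'(\tau).
\]
Since $a\ge d$, the ratio $(a-d\tau)/(a-dy)$ lies between $1$ and $(1-\tau)/(1-y)$. Recall that $y<1/d$. Hence
\[
\partial_\tau U\ge\log\frac{h(y)}{h(\tau)}>0\quad(\tau<y),\qquad
\partial_\tau U\le\log\frac{h(y)}{h(\min\{\tau,1/d\})}<0\quad(\tau>y).\qedhere
\]
\end{proof}

\subsection{The rank of almost every sparse graph}\label{sec:rank}

A random edge is unlikely to fall in the closure unless the closure is dense, and a dense closure contains a large clique. This principle is used in~\cite{LNPR}. We need a form of it that is strong enough to survive a union bound over all sets of edges.

For a graph $G$ on $[n]$, let $F_\gamma(G)$ be the set of edges of $\cl(G)$ that lie in no body with at least $\gamma n$ vertices.

\begin{lemma}\label{lem:dense}
Fix $\gamma\in(0,1)$. For large $n$, every graph $G$ on $[n]$ satisfies $|F_\gamma(G)|\le\gamma^{1/(d+1)}n^2$. The bodies with at least $\gamma n$ vertices have total size less than $2n$, so there are fewer than $2/\gamma$ of them.
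\end{lemma}

\begin{proof}
Suppose that $F_\gamma(G)$ has more than $\rho n^2$ edges, where $\rho=\gamma^{1/(d+1)}$. By convexity, some $d+1$ vertices have at least
\[
n\binom{2\rho n}{d+1}\Big/\binom{n}{d+1}\ge\gamma n
\]
common neighbours in $F_\gamma(G)$. By (R4), all these vertices lie in one body, a contradiction.

Any $k$ bodies have total size at most $n+k^2d$. For large $n$ this rules out $k=\lceil2/\gamma\rceil$ bodies of size at least $\gamma n$, and gives the second claim.
\end{proof}

\begin{proposition}\label{prop:rank}
Fix $C,C',\eps>0$ and $\delta\in(0,1)$. For large $n$ and $m\le Cn$, all but a fraction $\e^{-C'n}$ of the graphs $G$ on $[n]$ with $m$ edges have the following property. There is a family $\K$ of $O(1)$ bodies, containing every body with at least $\delta n$ vertices, such that
\begin{equation}\label{eq:rank}
m-r(G)\le\sum_{K\in\K}\ex(K)+\eps n .
\end{equation}
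\end{proposition}

\begin{proof}
Choose an integer $L\ge3$ with $2^{1+C}(5/L^2)^{\eps/3}\le\e^{-C'-1}$. Put $\gamma_0=\delta$. Choose $\gamma_1>\dots>\gamma_L$ successively, with $\gamma_{i+1}<\gamma_i$ so small that
\[
2^{2/\gamma_i}\,3^C\,\bigl(3\gamma_{i+1}^{1/(d+1)}\bigr)^{\eps/3}\le\e^{-C'-1}.
\]
Let $e_1,\dots,e_m$ be a uniform sequence of distinct pairs, forming a graph $G$. Given any of the others, each $e_j$ is uniform on at least $2n^2/5$ pairs. We exclude two kinds of events.
\begin{enumerate}[(i)]
\item Some set of at most $2n/L$ vertices spans at least $\eps n/3$ edges. This has probability at most $2^n2^m(5/L^2)^{\eps n/3}$.
\item For a given $i<L$, there are a family $\K$ of at most $2/\gamma_i$ vertex sets and disjoint $J_0,J\subseteq[m]$ with $|J|\ge\eps n/3$, such that $e_j\in F_{\gamma_{i+1}}(G')$ for all $j\in J$. Here $G'$ consists of the complete graphs on the members of $\K$ and the edges indexed by $J_0$.

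For fixed $\K,J_0,J$, expose the edges indexed by $J_0$ first and apply Lemma~\ref{lem:dense}. The union bound shows that this event has probability at most $2^{2n/\gamma_i}3^m\bigl(3\gamma_{i+1}^{1/(d+1)}\bigr)^{\eps n/3}$.
\end{enumerate}
The total probability is at most $(L+1)\e^{-(C'+1)n}\le\e^{-C'n}$. Suppose that none of these events occurs.

By Lemma~\ref{lem:dense} there is $i<L$ such that the bodies of $G$ with size in $[\gamma_{i+1}n,\gamma_in)$ have total size at most $2n/L$. Let $W$ be their union. Let $\K$ be the family of bodies of size at least $\gamma_in$, and let $G_\K$ be the union of the complete graphs on them. These bodies have only $O(1)$ shared vertices, so (R1) gives
\[
r(G_\K)\ge d\sum_{K\in\K}|K|-O(1).
\]
Since $G_\K\subseteq\cl(G)$, we can add $r(G)-r(G_\K)$ edges of $G$ to $G_\K$ and obtain a graph $G'$ with $\cl(G')=\cl(G)$. Let $J_0$ index these edges.

Every other edge of $G$ lies inside a member of $\K$, or inside $W$, or in $F_{\gamma_{i+1}}(G')$. By (i) and (ii),
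\[
m\le r(G)-r(G_\K)+\sum_{K\in\K}e(K)+\frac{2\eps n}{3},
\]
and~\eqref{eq:rank} follows.
\end{proof}

The sum in~\eqref{eq:rank} is at most $\ex(\bigcup_{K\in\K}K)+O(1)$, while $m-r(G)\ge\ex(S)$ for every set $S$. This proves the formula in Remark~\ref{rem:types}.

\subsection{Small sets in a random core}

From here to the end of Section~\ref{sec:core}, $H$ is the random graph of Theorem~\ref{thm:core}, and $\lambda\ge\lambda_*$ is defined by $\theta(\lambda)=2b$.

\begin{lemma}\label{lem:small}
There are $\delta_0,c_0,C_0>0$ such that whp $H$ has the following properties.
\begin{enumerate}[(S1)]
\item Every nonempty set $T$ of at most $\delta_0s$ vertices has $e(T)<\frac65|T|$.
\item Let $|T|\le\delta_0s$. If every vertex of $T$ has at least two neighbours in $T$ and at most $d-1$ outside $T$, then $e(T)=|T|$.
\item Every set of at least $\delta_0s/2$ vertices, all of degree $d+1$, has at least $c_0s$ edges leaving it.
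\item The squares of the degrees sum to at most $C_0s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:simple} we may work with $H^*$, taking $x$ with $\theta(x)=2\mu/s$. Property (S4) follows from the convergence of the second moment.

By the local limit theorem, the joint law of any $t\le s/2$ degrees is at most a constant times the product law. Consider the choices of a $t$-set $T$ and of $k$ edges inside it. Require that a vertex of $T$ with degree $D$ and $i$ chosen half-edges has $(D,i)$ in a given admissible set. For every $z>0$, the expected number of choices is at most
\begin{equation}\label{eq:firstmoment}
O(1)\binom st\frac{\Gamma(z)^t}{z^{2k}}\,\frac{(2k-1)!!}{(2\mu-2k)^k},\qquad
\Gamma(z)=\sum_iz^i\,\E\Bigl[\binom Di\mathbf 1\{(D,i)\text{ admissible}\}\Bigr].
\end{equation}

For (S1), admit all pairs and take $z=1$ and $k=\lceil6t/5\rceil$. Then~\eqref{eq:firstmoment} is at most $(O(1)(t/s)^{1/5})^t$. The sum over $1\le t\le\delta_0s$ tends to zero if $\delta_0$ is small.

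For (S2), admit the pairs with $i\ge2$ and $D\le i+d-1$. Then
\[
\Gamma(z)=\binom{d+1}{2}\Prob(D=d+1)\,z^2+O(z^3).
\]
By (S1) we need only consider $k=t+j$ with $1\le j\le t/5$. Use $\binom st\le(\e s/t)^t$, $(2k-1)!!\le\sqrt2\,(2k/\e)^k$ and $(k/t)^t\le\e^j$. This bounds~\eqref{eq:firstmoment} by
\[
O(1)\Bigl(\frac{s\,\Gamma(z)}{z^2(\mu-k)}\Bigr)^t\Bigl(\frac{k}{z^2(\mu-k)}\Bigr)^j .
\]
By~\eqref{eq:moments}, $\frac s\mu\binom{d+1}{2}\Prob(D=d+1)=dy(x)\to dy(\lambda)<1$. Choose $z$ small, and then $\delta_0$ small. The first base is then bounded away from $1$, and the second is $O(t/s)$ and at most $1/2$. The sum over $t$ and $j$ is $O(1/s)$.

For (S3), condition on the degrees. Whp a fraction $y(\lambda)+o(1)<1/2$ of the half-edges belongs to vertices of degree $d+1$. So a set as in (S3) has $2\beta\mu$ half-edges, with $\beta$ bounded away from $0$ and at most $1/2$. For given $\beta$ there are at most $\exp\{2\mu\Ent(\beta)/(d+1)\}$ such sets. The probability that exactly $k$ edges leave a given one is
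\[
2^k\binom\mu k\binom{\mu-k}{\beta\mu-k/2}\Big/\binom{2\mu}{2\beta\mu}.
\]
For $k\le c_0s$ and small $c_0$, this is at most $\exp\{-\frac34\mu\Ent(\beta)\}$. As $2/(d+1)\le2/3$, the union bound applies.
\end{proof}

\subsection{Saturated sets and the larger random graph}

We next show that every saturated set of intermediate size in $H$ has too few edges to be rigid. The degree constraint makes a direct computation awkward. We therefore follow the strategy of~\cite{CMS,AV} and find $H$ inside a larger graph with independent edges.

We use the following theorem~\cite{PSW,JL}. Let $c>\min_xx/P_d(x)$, and let $\lambda$ be the largest solution of $x/P_d(x)=c$. Then whp the core of $G(N,c/N)$ has
\begin{equation}\label{eq:psw}
(P_{d+1}(\lambda)+o(1))N\ \text{ vertices and }\ \bigl(\tfrac12\lambda P_d(\lambda)+o(1)\bigr)N\ \text{ edges}.
\end{equation}
By Lemma~\ref{lem:calib}(b), this applies to our $\lambda$ with $c=\lambda/P_d(\lambda)$. The ratio of edges to vertices in~\eqref{eq:psw} then tends to $\theta(\lambda)/2=b$.

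\begin{proposition}\label{prop:sat}
For every $\delta\in(0,\delta_0]$ there is $\eps>0$ such that whp every saturated set $K$ of $H$ with $\delta s\le|K|\le(1-\delta)s$ has $\ex(K)<-\eps s$.
\end{proposition}

\begin{proof}
Let $c=\lambda/P_d(\lambda)$. The proof has three steps.

\medskip
\noindent\textbf{Step 1.} \emph{Let $G=G(N,p)$ with $Np\to c$. For every $\delta'>0$ there is $\eps>0$ such that, for large $N$ and with probability at least $1-\e^{-\eps N}$, no saturated set $S$ of $G$ satisfies}
\begin{equation}\label{eq:badset}
|S|\ge\delta'N,\quad\ex(S)\ge-\eps N,\quad\df(G[S])\le\eps N,\quad
|V(\text{core of }G[S])|\le(P_{d+1}(\lambda)-\delta')N .
\end{equation}

For a large constant $C$, the graph has at most $CN$ edges, except with probability $\e^{-N}$. Fix the size $n=\beta N$ of $S$, its number $m\le CN$ of edges, its deficiency, and the number $\tau n$ of its vertices outside its core. There are polynomially many choices. Put $a=\max\{d,m/n\}$ and $x=c\beta$.

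A given $S$ is saturated with probability $(1-P_d(x)+o(1))^{N-n}$, independently of $G[S]$. By Proposition~\ref{prop:upper}(a), the expected number of sets with these parameters is at most $\exp\{N(\Phi+\eps')\}$. Here $\eps'$ can be made arbitrarily small by the choice of $\eps$, and
\begin{align*}
\Phi&=\Ent(\beta)+(1-\beta)\log(1-P_d(x))+\beta\bigl[U(a,\tau)+a\log x-x/2\bigr]\\
&=-\kl(\beta\,|\,P_d(x))+\beta\bigl[U(a,\tau)-g_a(x)\bigr].
\end{align*}
By Proposition~\ref{prop:upper}(b) and Lemma~\ref{lem:calib}(a), we have $U(a,\tau)\le g_a(\lambda(a))\le g_a(x)$. So $\Phi\le0$, and equality requires
\[
\beta=P_d(x),\qquad x=\lambda(a),\qquad\tau=y(x).
\]
In that case $x\ge\lambda_*$ and $x/P_d(x)=c$. Lemma~\ref{lem:calib}(b) gives $x=\lambda$, and hence $\beta(1-\tau)=P_{d+1}(\lambda)$. The last condition in~\eqref{eq:badset} excludes this. So the continuous function $\Phi$ is bounded away from zero on the compact set of remaining values of $(\beta,a,\tau)$, and the claim follows.

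\medskip
\noindent\textbf{Step 2.} \emph{There are $N$ and $p$, with $Np\to c$ and $s/N\to P_{d+1}(\lambda)$, such that the core of $G(N,p)$ has exactly $s$ vertices and $\mu$ edges with probability $\e^{-o(s)}$.}

For any $N,p,s,\mu$, the probability in question is
\begin{equation}\label{eq:coreprob}
\binom Ns\,M(s,\mu)\,p^\mu(1-p)^{\binom s2-\mu}\,Q_p(N-s,s).
\end{equation}
Here $Q_p(t,s)$ is the probability that the edges of $G(t+s,p)$ meeting a given $t$-set form an attachment. It is nonincreasing in $s$.

By~\eqref{eq:psw}, we can choose $N'=(1+o(1))s/P_{d+1}(\lambda)$ and $p=c/N'$ so that whp the core of $G(N',p)$ has between $s$ and $s+o(s)$ vertices, and $\mu+o(s)$ edges. Some pair $(s',\mu')$ in this range has probability at least $(N')^{-3}$.

Put $N=N'-s'+s$. When $(N',s',\mu')$ is replaced by $(N,s,\mu)$, the factor $Q_p$ in~\eqref{eq:coreprob} does not decrease. By~\eqref{eq:M} and~\eqref{eq:simple}, the product of the other factors changes by $\e^{o(s)}$.

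\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.} Condition $G=G(N,p)$ on the event of Step~2. After relabelling, its core has the law of $H$, and we identify the two. The conclusion of Step~1, with $\delta'=\delta P_{d+1}(\lambda)/2$, still holds whp. Assume this and (S1). Suppose that $K$ is saturated in $H$, with $\delta s\le|K|\le(1-\delta)s$ and $\ex(K)\ge-\eps s$.

We claim that the saturation of $K$ in $G$ meets $V(H)$ only in $K$. If not, let $v$ be the first vertex of $H$ to be added, and let $W$ be the set of vertices added before it. Since $K$ is saturated in $H$, the vertex $v$ has a neighbour in $W$. So at least $d|W|+1$ edges of $G[V(H)\cup W]$ meet $W$. But $W$ lies outside the core, so deleting its vertices in the peeling order removes at most $d|W|$ such edges. This proves the claim.

Let $K_0$ be the vertex set of the core of $H[K]$ if that core is nonempty, and let $K_0=K$ otherwise. Then $\ex(K_0)\ge-\eps s$, and $|K_0|\ge\delta s$ by (S1). Let $S$ be the saturation of $K_0$ in $G$, so that $\ex(S)\ge\ex(K_0)$.

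The core of $G[S]$ lies in $H$, so by the claim it is the core of $H[K]$. It therefore has at most $(1-\delta)s$ vertices. Moreover
\[
\df(G[S])=\ex(\text{core})-\ex(S)\le\ex(\text{core})-\ex(K_0)\le\eps s .
\]
Thus $S$ satisfies~\eqref{eq:badset}, a contradiction.
\end{proof}

\subsection{Rigidity of the random core}\label{sec:core}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We show that whp $H$ is rigid or independent, which gives the rank. Fix a small $\delta\in(0,\delta_0]$, and assume (S1)--(S4).

\medskip
\noindent\textbf{Step 1.} \emph{A body with more than $(1-\delta)s$ vertices contains every vertex.}

Let $K$ be such a body, and suppose that its complement $T$ is nonempty. Each vertex of $T$ has at most $d-1$ neighbours in $K$, and hence at least two in $T$. By (S2), $H[T]$ is a union of cycles, and each of its vertices has exactly $d-1$ neighbours in $K$.

Take one cycle $v_1,\dots,v_k$. If all its vertices had the same neighbours in $K$, then $v_1,v_2,v_3$ and one common neighbour would span at least five edges, against (S1). We may therefore number the cycle so that some $w\in K$ is adjacent to $v_k$ but not to $v_1$.

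Start from the complete graph on $K$. Add $v_1$, joined to $w$ and to its own $d-1$ neighbours in $K$. For $i=2,\dots,k-1$, add $v_i$, joined to $v_{i-1}$ and to its neighbours in $K$. By (R1) and (R2) this graph is rigid. Now delete $v_1w$ and add $v_k$ with its $d+1$ edges in $H$. By (R3) the result is rigid, and it is contained in $\cl(H)$. This contradicts the maximality of $K$.

\medskip
\noindent\textbf{Step 2.} \emph{Whp, $H$ is rigid or has no body with at least $\delta s$ vertices.}

Take $\eps$ from Proposition~\ref{prop:sat}. By~\eqref{eq:M} and~\eqref{eq:simple}, $H$ is uniform on a fraction $\e^{-O(s)}$ of the graphs on $[s]$ with $\mu$ edges. So Proposition~\ref{prop:rank} applies. Whp it gives a family $\K$ of bodies, containing all those of size at least $\delta s$, with
\[
\sum_{K\in\K}\ex(K)\ge\mu-r(H)-\frac{\eps s}{2}\ge-\frac{\eps s}{2}.
\]
Suppose $H$ is not rigid. By Step~1, every body has at most $(1-\delta)s$ vertices. Bodies with fewer than $\delta s$ vertices have negative excess by (S1). The others are saturated, so their excess is below $-\eps s$. Hence there are no others.

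\medskip
\noindent\textbf{Step 3.} \emph{Few graphs are dependent and have no large body.}

Let $\mathcal B$ be the set of graphs counted by $M(s,\mu)$ that satisfy (S1)--(S4), are not independent, and have no body with at least $\delta s$ vertices. Let $H\in\mathcal B$. Call an ordered pair $(u,v)$ \emph{movable} if $uv$ is an edge of some circuit of $H$ and $\deg v\ge d+2$.

There are at least $c_1s$ movable pairs, where $c_1=\min\{c_0,\delta_0/2\}$ does not depend on $\delta$. To see this, take a circuit. It has minimum degree at least $3$, so by (S1) it meets more than $\delta_0s$ vertices. If half of them have degree at least $d+2$ in $H$, we are done. Otherwise let $S$ be the set of its vertices of degree $d+1$ in $H$. All edges at $S$ belong to the circuit, so each edge leaving $S$ gives a movable pair. By (S3) there are at least $c_0s$ of these.

Put $\rho=\delta^{1/(2d+2)}$. By Lemma~\ref{lem:dense}, $\cl(H)$ has at most $\rho^2s^2$ edges. So at most $2\rho s$ vertices have degree above $\rho s$ in $\cl(H)$. By (S4) and the Cauchy--Schwarz inequality, their degrees in $H$ sum to at most $s\sqrt{2\rho C_0}$, which is at most $c_1s/2$ for small $\delta$.

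Let $\mathcal T$ be the set of triples $(H,u,v)$ such that $H\in\mathcal B$, the pair $(u,v)$ is movable, and $u$ has degree at most $\rho s$ in $\cl(H)$. We have shown that
\[
|\mathcal T|\ge|\mathcal B|\,c_1s/2 .
\]

Map such a triple to $(H',u)$, where $H'=H-uv$. Since $uv$ lies in a circuit, $\cl(H')=\cl(H)$. So $u$ has at most $\rho s$ neighbours in $\cl(H')$, and $v$ is one of them. Each image therefore has at most $\rho s$ preimages.

In $H'$, the vertex $u$ has degree at least $d$ and all other vertices have degree at least $d+1$. So for each of the at least $s/2$ non-neighbours $v'$ of $u$, the graph $H'+uv'$ is counted by $M(s,\mu)$. The triple $(H'+uv',u,v')$ determines $(H',u,v')$, and there are $2\mu M(s,\mu)$ triples consisting of such a graph and an oriented edge. Hence there are at most $4\mu M(s,\mu)/s$ images, and
\[
\frac{|\mathcal B|}{M(s,\mu)}\le\frac{8\rho\mu}{c_1s}.
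\]

By Steps~2 and~3, the probability that $H$ is neither rigid nor independent is at most $8\rho b/c_1+o(1)$. Let $\delta\downarrow0$.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By passing to subsequences, we may assume that $m/n\to a\in[d,C]$. Let $\lambda,y,\eta,\sigma^2$ be as in the statement. Since $\alpha'(\lambda_*)>0$, the solution $\lambda$ exists for large $n$ even if $m<dn$, and $\lambda\to\lambda(a)$. Put
\[
\Theta=\Bigl(\frac n\lambda\Bigr)^m\bigl(f_d(\lambda)\e^{-\lambda/2}\bigr)^n=n^m\e^{ng_{m/n}(\lambda)} .
\]
Classify rigid graphs by the number $t$ of vertices outside the core. By~\eqref{eq:peel} and Proposition~\ref{prop:upper}, for each fixed $\delta>0$ the values with $|t-yn|>\delta n$ contribute at most $\Theta\e^{-\Omega(n)}$. Take $\delta$ small. By~\eqref{eq:peel}, each remaining $t$ contributes
\begin{equation}\label{eq:term}
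\binom nt\,A(n,t)\,M(s,\mu)\,\Prob(H\text{ is rigid}),\qquad s=n-t,\quad\mu=m-dt,
\end{equation}
where $H$ is uniform among the graphs counted by $M(s,\mu)$. Note that $\mu\ge ds-\ell$. Write $t=yn+u\sqrt n$. Since $m=n(\lambda/2+dy)$, we have $\mu=\lambda n/2-du\sqrt n$.

\medskip
\noindent\textbf{Step 1.} \emph{Domination.} Use~\eqref{eq:M} with $x=\lambda$, and bound the probability of the sum by $O(n^{-1/2})$. With Stirling's formula and $A(n,t)\le(n^d/d!)^t$, this bounds~\eqref{eq:term} by $O(n^{-1})\,n^m\e^{nU_n(t/n)}$. Here $U_n$ is given by~\eqref{eq:U} with $m/n$ in place of $a$, the present $\lambda$, and $I=0$.

As in Proposition~\ref{prop:upper}, $U_n(y)=g_{m/n}(\lambda)$ and $U_n'(y)=0$. Since $\lambda\ge2d(1-y)-o(1)$,
\[
U_n''(y)=-\frac1{y(1-y)}+\frac{2d^2}{\lambda}\le-\frac{1-dy}{y(1-y)}+o(1),
\]
which is bounded away from zero. So for small $\delta$, the term~\eqref{eq:term} is $O(\Theta n^{-1}\e^{-c'u^2})$ for some $c'>0$.

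\medskip
\noindent\textbf{Step 2.} \emph{Bounded $u$.} Write $\theta=\theta(\lambda)$. By~\eqref{eq:moments}, the variance of $D$ with parameter $\lambda$ is $v=\theta(1+dy-y\theta)$. For bounded $u$ we have $2\mu/s\to\theta(\lambda(a))\ge2d$. So $\Prob(H\text{ is rigid})\to1$ by Theorem~\ref{thm:core}, and~\eqref{eq:simple} applies.

Lemma~\ref{lem:attach}(a), Stirling's formula and the local limit theorem give, uniformly for bounded $u$,
\begin{align*}
A(n,t)&\sim(1-dy)\,\e^{-\binom d2y}\Bigl(\frac{n^d}{d!}\Bigr)^t,\\
\binom ntf_{d+1}(\lambda)^s\Bigl(\frac{\lambda^d}{d!}\Bigr)^t&\sim\frac{f_d(\lambda)^n}{\sqrt{2\pi ny(1-y)}}\exp\Bigl(-\frac{u^2}{2y(1-y)}\Bigr),\\
\frac{(2\mu)!}{2^\mu\mu!}&\sim\sqrt2\,(\lambda n)^\mu\exp\Bigl(-\frac{\lambda n}{2}+\frac{d^2u^2}{\lambda}\Bigr),\\
\Prob(D_1+\dots+D_s=2\mu)&\sim\frac{1}{\sqrt{2\pi n(1-y)v}}\exp\Bigl(-\frac{(\theta-2d)^2u^2}{2(1-y)v}\Bigr).
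\end{align*}
Hence~\eqref{eq:term} is asymptotic to
\[
\Theta\;\frac{\sqrt2\,(1-dy)\exp\bigl(-\binom d2y-\frac\eta2-\frac{\eta^2}{4}\bigr)}{2\pi n\sqrt{y(1-y)^2v}}\;\e^{-Qu^2/2},
\qquad
Q=\frac1{y(1-y)}-\frac{2d^2}{\lambda}+\frac{(\theta-2d)^2}{(1-y)v}.
\]

\medskip
\noindent\textbf{Step 3.} \emph{Summation.} By Step~1, summing over $t$ replaces $\e^{-Qu^2/2}$ by $(1+o(1))\sqrt{2\pi n/Q}$. Finally, $\lambda=(1-y)\theta$ gives
\begin{align*}
y(1-y)^2vQ&=\lambda\Bigl[(1+dy-y\theta)\Bigl(1-\frac{2d^2y}{\theta}\Bigr)+\frac{y(\theta-2d)^2}{\theta}\Bigr]\\
&=\lambda(1-dy)\Bigl(1-2dy+\frac{2d^2y}{\theta}\Bigr)=2(1-dy)\sigma^2 .
\end{align*}
This yields~\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:min}]
The minimally rigid graphs are the rigid graphs with $m=dn-\ell$ edges. For this $m$ we have $\lambda=\lambda_*+O(1/n)$. Since $g_{m/n}$ is stationary at $\lambda$, replacing $\lambda$ by $\lambda_*$ changes $\Theta$ by a factor $1+O(1/n)$. By~\eqref{eq:alphaprime}, $\sigma^2\to\lambda_*(1-dy_*)/2$. Substitute in~\eqref{eq:main}.
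\end{proof}

\appendix
\section{Appendix}

\subsection{Graphs with $d$ edge-disjoint spanning trees}

Let $r(G)$ now be the largest number of edges in a union of $d$ forests of $G$. This is the rank function of a matroid, the $d$-fold union of the cycle matroid. Section~2 uses only the matroid axioms and (R1)--(R4). To justify Remark~\ref{rem:trees}, it therefore suffices to check these four facts with $\ell=d$.

For $k\ge2d$, the complete graph on $k$ vertices contains $d$ edge-disjoint spanning trees. This gives (R1), additivity being clear. It also shows that a graph with at least $2d$ vertices has complete closure exactly when it contains $d$ such trees.

For (R2), put the edges at $v$ into different forests.

For (R3), suppose first that $uw$ belongs to one of the $d$ trees. Subdivide it by the new vertex, and attach that vertex as a leaf to the other $d-1$ trees. If $uw$ belongs to no tree, attach the new vertex as a leaf to all of them.

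For (R4), let $a_0,\dots,a_d$ be the smaller side, and label $d^2$ vertices of the larger side $w_{ij}$, with $i,j\in[d]$. Tree $i$ contains the paths $a_0w_{ij}a_j$ for $j\in[d]$. The remaining $d-1$ edges at $w_{ij}$ attach it as a leaf to the other trees. Any further vertices are added by (R2).

\end{document}
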